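# A polynomial bound in Shirshov's height theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an $l$-generated associative algebra satisfying a polynomial identity of degree $n$ has Shirshov height at most $680\,l\,n^5\log_2 n$ over the words of length less than $n$. The best previous bound was $l\,n^{O(\log n)}$. The result holds over every field, and over every commutative ring if the identity is admissible. We show that a normal word contains only polynomially many disjoint short aperiodic factors.

## 1. Introduction

Let $R$ be a commutative ring with $1$, and let $A$ be an associative $R$-algebra with $l$ generators. Assume that $A$ satisfies an *admissible* multilinear identity of degree $n\ge2$:

$$z_1z_2\cdots z_n=\sum_{\sigma\in S_n\setminus\{\mathrm{id}\}}c_\sigma\, z_{\sigma(1)}\cdots z_{\sigma(n)},\qquad c_\sigma\in R. \tag{1}$$

Over a field, every nonzero polynomial identity of degree at most $n$ implies one of this form.

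Shirshov's height theorem [Sh] says that, for some $h$, the algebra $A$ is spanned by products $v_1^{k_1}\cdots v_h^{k_h}$, where $k_i\ge 0$ and the $v_i$ are words of length less than $n$ in the generators. The least such $h$ is the *height* of $A$.

### Previous results

The problem of estimating the height is surveyed in [BK, §1]. The successive upper bounds are as follows.

| Source | Upper bound |
|---|---|
| Shirshov | primitive recursive |
| Kolotov | $l^{\,l^n}$ |
| Belov | $2n\,l^{\,n+1}$ |
| Belov–Kharitonov [BK], see also [Kh] | $l\,n^{(12+o(1))\log_3 n}$ |

For $l\ge2$, generic matrices give the lower bound $(l-1)\lfloor n/2\rfloor^2+1$ [BK, §1]. To my knowledge, it has remained open whether the height is bounded by a polynomial in $l$ and $n$.

For the particular identity $z^n=0$, polynomial bounds on the nilpotency index are due to Razmyslov [Ra] in characteristic zero and to Domokos [Do] in positive characteristic. These results do not bound the height of a general PI-algebra.

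### New results

Put
$$B=340\,l\,n^5\log_2 n .$$

**Theorem A.** *The algebra $A$ is spanned by words $W$ having both of the following properties.*

1. *$W$ is a product of at most $2B$ powers of words of length less than $n$.*
2. *$W$ is a product of at most $nB$ powers of Lyndon words of length less than $n$.*

*More precisely, every word is equal in $A$ to a linear combination of such words of the same length.*

Thus, for $l\ge 2$, the largest possible height lies between $\Omega(l n^2)$ and $O(l n^5\log n)$. We also obtain a polynomial bound in the Kurosh problem for PI-algebras.

**Corollary.** *If every Lyndon word of length less than $n$ is integral over $R$ of degree at most $d$ in $A$, then $A$ is spanned by words of length at most $340\,d\,l\,n^7\log_2 n$.*

*Proof.* A word with property 2 and length greater than $n^2Bd$ contains the $d$-th power of a Lyndon word of length less than $n$. It is therefore a linear combination of shorter words. Now apply Theorem A and induct on the length. ∎

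To state the main intermediate result, identify the alphabet with $X=\{1<\dots<l\}$ and order words lexicographically. Let $T\subseteq R\langle X\rangle$ be the span of the elements

$$V_0V_1\cdots V_nV_{n+1}-\sum_{\sigma\ne\mathrm{id}}c_\sigma\,V_0V_{\sigma(1)}\cdots V_{\sigma(n)}V_{n+1}, \tag{2}$$

where the $V_i$ are words and $V_1,\dots,V_n$ are nonempty. These elements vanish in $A$.

When $R$ is a field, call a word *normal* if it is not congruent modulo $T$ to a linear combination of smaller words of the same length. Every word is congruent to a linear combination of normal words of the same length. Let $p_W(L)$ denote the number of distinct factors (contiguous subwords) of length $L$ of a word $W$.

**Theorem B.** *Over any field, every normal word $W$ satisfies*
$$p_W(L)\le l\,n^2\,L\,\lceil\log_2L\rceil\,(L+5n^2)\qquad\text{for all }L\ge3 .$$

The bound of [BK] applies to all words that are not $n$-divisible, a class containing the normal words. Our proof uses linear algebra as well as combinatorics of words. It settles the question for algebras, but makes no claim about that larger class of words.

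### Method

For property 2 of Theorem A we use the work of Gateva-Ivanova and Fløystad [GF]. They show that the words avoiding an antichain of Lyndon words are exactly the Poincaré–Birkhoff–Witt (PBW) monomials in the surviving Lyndon words, the *Lyndon atoms*. They also show that each obstruction in the antichain is a product of two atoms.

We apply this to the antichain whose atoms are all Lyndon words of length less than $n$. Property 2 then reduces to counting disjoint short aperiodic factors in a normal word, as does property 1 by a periodicity argument (§2).

To count them, we use identity (1) with a second, non-lexicographic order, given by a quadratic energy. Words that are irreducible for this order can be counted efficiently (§3). A dimension argument transfers that count to the lexicographically normal words (§4). The proof is completed in §5.

Until the last paragraph of §5, $R$ is a field.

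## 2. Reduction to short obstructions

By (2), we have the following criterion.

> **(N)** Suppose that $W=V_0V_1\cdots V_nV_{n+1}$ with $V_1,\dots,V_n$ nonempty. If every nontrivial permutation of $V_1,\dots,V_n$ produces a smaller word, then $W$ is not normal.

A word $z=z_1\cdots z_m$ has *period* $t\ge1$ if $z_i=z_{i+t}$ whenever both letters exist. Call $z$ *aperiodic* if it has no period less than $n$. An aperiodic word has length at least $n$, and a word with an aperiodic factor is itself aperiodic.

Let $s(W)$ be the largest number of pairwise disjoint occurrences in $W$ of aperiodic words of length at most $2n$.

A *Lyndon word* is a nonempty word that is strictly smaller than each of its nontrivial cyclic shifts. We use four standard facts; see [Lo, Ch. 5] and [GF, §4].

* **(L1)** Every word has the form $v_1^{k_1}\cdots v_r^{k_r}$, with Lyndon words $v_1>\dots>v_r$ and all $k_i\ge1$.
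* **(L2)** A Lyndon word of length at least $2$ is a product of two Lyndon words.
* **(L3)** No nonempty proper prefix of a Lyndon word is also a suffix of it.
* **(L4)** If $u<v$ are Lyndon words and $a,b\ge1$, then $u^av^b$ is a Lyndon word.

Let $\mathcal O$ be the set of Lyndon words of length at least $n$ all of whose proper Lyndon factors have length less than $n$. In the terminology of [GF], this is the antichain whose atoms are the Lyndon words of length less than $n$.

**Lemma 1.**

(a) *Every word in $\mathcal O$ is aperiodic and has length at most $2n-2$.*

(b) *Let $P$ be a factor of a normal word, and suppose that $P$ has no factor in $\mathcal O$. Then $P$ is a product of at most $n-1$ powers of Lyndon words of length less than $n$.*

*Proof.* Part (a) follows from (L3) and (L2).

For (b), write $P=v_1^{k_1}\cdots v_r^{k_r}$ as in (L1). Every Lyndon word of length at least $n$ has a factor in $\mathcal O$, so $|v_i|<n$ for all $i$. This is the PBW form of [GF, Theorem A].

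Put $V_i=v_i^{k_i}$. For $i<j$, the word $V_jV_i$ is Lyndon by (L4), so $V_jV_i<V_iV_j$. Any nontrivial rearrangement of the $V_i$ can therefore be sorted back by adjacent swaps, each of which strictly increases the word. If $r\ge n$, criterion (N) contradicts normality. ∎

**Lemma 2.** *Every aperiodic word has an aperiodic factor of length less than $2n$.*

*Proof.* Let $z_1\cdots z_m$ be a shortest aperiodic factor, and suppose that $m\ge2n$. Then $z_1\cdots z_{m-1}$ has a period $t<n$, and $z_2\cdots z_m$ has a period $t'<n$. Since $m-t-t'\ge2$,
$$z_m=z_{m-t'}=z_{m-t'-t}=z_{m-t}.$$
Hence $z_1\cdots z_m$ has period $t$, a contradiction. ∎

**Proposition 3.** *A normal word $W$ is a product of at most $n(s(W)+1)$ powers of Lyndon words of length less than $n$. It is also a product of at most $2(s(W)+1)$ powers of words of length less than $n$.*

*Proof.* Repeatedly remove the shortest prefix that has a factor in $\mathcal O$. This gives
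$$W=(P_1a_1)\cdots(P_ka_k)P_{k+1},$$
where the $a_i$ are letters and no $P_i$ has a factor in $\mathcal O$. Lemma 1(a) gives $k\le s(W)$. Since letters are Lyndon words, Lemma 1(b) proves the first claim.

For the second claim, repeatedly remove the shortest aperiodic prefix instead. We obtain a factorization of the same shape, and $k\le s(W)$ by Lemma 2. Each $P_i$ now has a period $t<n$, so $P_i=v^ev'$ with $e\geq 0$ and $|v'|<|v|=t$. The word $v'$ followed by one more letter still has length less than $n$. Thus each of the $k+1$ pieces is a product of at most two powers of words of length less than $n$. ∎

It remains to bound $s(W)$.

## 3. Counting thin arrays

Fix integers $N,L\ge1$. A *row* is a sequence of integers $r=(r_0,r_1,\dots,r_{L+1})$ with
$$r_0\in\{0,\dots,N-1\},\qquad r_1,\dots,r_L\in X,\qquad r_{L+1}\in\{1,\dots,N\}.$$
An *array* is a set of $N$ rows whose first entries are distinct and whose last entries are distinct.

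For $0\le j\le L$, cut a row after its entry $r_j$ and read both halves *away from the cut*:
$$\lambda_j(r)=(r_j,r_{j-1},\dots,r_0),\qquad \rho_j(r)=(r_{j+1},\dots,r_{L+1}).$$
We compare these sequences lexicographically. Distinct rows of an array have distinct $\lambda_j$ and distinct $\rho_j$. For $1\le j\le L$,

$$\lambda_j(r)=(r_j,\lambda_{j-1}(r)),\qquad \rho_{j-1}(r)=(r_j,\rho_j(r)). \tag{3}$$

Consequently, two rows with the same $j$-th entry compare in the same way at cuts $j-1$ and $j$, both on the left and on the right.

Define a strict partial order on the rows of an array by
$$r\prec_j r'\iff \lambda_j(r)<\lambda_j(r')\ \text{ and }\ \rho_j(r)<\rho_j(r').$$
Let $h_j(r)$ be the largest number of rows in a $\prec_j$-chain with top element $r$. The array is *thin* if $h_j(r)\le n$ for all $j$ and $r$.

The next lemma is a version of the path-crossing inequality familiar from last-passage percolation.

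**Lemma 4.** *Let $1\le j\le L$, and put $f=h_{j-1}$ and $g=h_j$. Suppose that two rows of an array satisfy*
$$r_j=r'_j,\qquad \lambda_j(r)<\lambda_j(r'),\qquad \rho_j(r)>\rho_j(r').$$
*Then $f(r)-g(r)\le f(r')-g(r')$.*

*Proof.* We induct on $f(r)+g(r')$. The claim is clear if $f(r)\le f(r')$ and $g(r')\le g(r)$. Otherwise one of the following cases applies.

*Case 1: $f(r)>f(r')$.* Choose a row $b\prec_{j-1}r$ with $f(b)=f(r)-1$. Since $f(b)\ge f(r')$, we have $b\not\prec_{j-1}r'$. But $\lambda_{j-1}(b)<\lambda_{j-1}(r)<\lambda_{j-1}(r')$, so
$$\rho_{j-1}(r')<\rho_{j-1}(b)<\rho_{j-1}(r).$$
The two outer sequences begin with $r_j$, so $b_j=r_j$. By (3), the pair $(b,r')$ satisfies the hypotheses of the lemma, and $b\prec_j r$. In particular $g(r)\ge g(b)+1$. By induction,
$$f(r)-g(r)\le f(b)-g(b)\le f(r')-g(r').$$

*Case 2: $g(r')>g(r)$.* Choose a row $b\prec_j r'$ with $g(b)=g(r')-1$. Since $g(b)\ge g(r)$, we have $b\not\prec_j r$. But $\rho_j(b)<\rho_j(r')<\rho_j(r)$, so
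$$\lambda_j(r)<\lambda_j(b)<\lambda_j(r').$$
Again $b_j=r_j$. The pair $(r,b)$ satisfies the hypotheses, and $b\prec_{j-1}r'$ by (3). In particular $f(r')\ge f(b)+1$. By induction,
$$f(r)-g(r)\le f(b)-g(b)\le f(r')-g(r').\qquad∎$$

**Proposition 5.** *Put $q=ln^2$. The number of thin arrays is at most*
$$D(N,L)=n^{2N}\binom{N+q}{q}^{L}.$$

The factor $n^{2N}$ arises as in Latyshev's count of permutations without long monotone subsequences (see [BK, §1]). The point of the proposition is that each of the $L$ inner columns contributes only a factor polynomial in $N$.

*Proof.* From a thin array, record the following data:

* the function $r_0\mapsto h_0(r)$;
* the function $r_{L+1}\mapsto h_L(r)$;
* for $1\le j\le L$, $a\in X$ and $1\le\alpha,\beta\le n$, the number
$$m_j(a,\alpha,\beta)=\#\{r:\ r_j=a,\ h_{j-1}(r)=\alpha,\ h_j(r)=\beta\}.$$

Each of the two functions has at most $n^N$ possibilities. For fixed $j$, the numbers $m_j$ are $q$ nonnegative integers with sum $N$. So there are at most $D(N,L)$ possible records. We show that the record determines the array.

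Let $C_j(\alpha)$ be the list of rows with $h_j=\alpha$, in increasing order of $\lambda_j$. These rows are pairwise $\prec_j$-incomparable, so the list is also in decreasing order of $\rho_j$. The *address* of a row at cut $j$ is the pair consisting of $\alpha=h_j(r)$ and the position of $r$ in $C_j(\alpha)$.

Fix $j\ge1$.

* Along $C_{j-1}(\alpha)$, the entries $r_j$ weakly decrease, because $\rho_{j-1}$ decreases. Among rows of this list with equal $r_j$, Lemma 4 shows that $h_j$ weakly decreases. So the pairs $(r_j,h_j(r))$ are in weakly decreasing lexicographic order.
* Along $C_j(\beta)$, the entries $r_j$ weakly increase, because $\lambda_j$ increases. Among rows of this list with equal $r_j$, Lemma 4 shows that $h_{j-1}$ weakly increases. So the pairs $(r_j,h_{j-1}(r))$ are in weakly increasing lexicographic order.

The rows counted by $m_j(a,\alpha,\beta)$ therefore form an interval of $C_{j-1}(\alpha)$ and an interval of $C_j(\beta)$. The locations of both intervals are determined by the numbers $m_j$. By (3), these rows appear in the same order in the two intervals. Hence the record and the address of a row at cut $j-1$ determine both its entry $r_j$ and its address at cut $j$.

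The lists $C_0(\alpha)$ are sorted by $r_0$, so the first recorded function determines the address at cut $0$ from $r_0$. The lists $C_L(\beta)$ are sorted by decreasing $r_{L+1}$, so the second recorded function determines $r_{L+1}$ from the address at cut $L$. Starting from each value of $r_0$, we thus recover the whole row. ∎

This reconstruction is similar to the decomposition of a flow into coherent routes in [DKK].

## 4. The factors of a normal word

Keep $N,L\ge1$ fixed, and introduce new letters $y_0,\dots,y_N$, called markers. A *marked word* is a word
$$y_{i_0}u_1y_{i_1}u_2\cdots u_Ny_{i_N},$$
where $u_k\in X^L$, $i_0=0$, $i_N=N$, and $(i_1,\dots,i_{N-1})$ is a permutation of $(1,\dots,N-1)$. Its rows $(i_{k-1},u_k,i_k)$ form an array. The array determines the marked word: start from $y_0$ and follow the rows.

Let $\mathcal S$ be the vector space with the marked words as a basis. Let $\mathcal T$ be the span of those expressions (2) in which

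* $V_0V_1\cdots V_{n+1}$ is a marked word,
* $V_0$ and $V_{n+1}$ are nonempty, and
* $|V_1|,\dots,|V_n|$ are positive multiples of $L+1$.

Permuting such pieces $V_1,\dots,V_n$ preserves the position of every letter modulo $L+1$, and fixes the first and last letters. So every term of such an expression is a marked word, and $\mathcal T\subseteq\mathcal S$.

**Proposition 6.** *The quotient $\mathcal S/\mathcal T$ is spanned by the marked words with thin arrays. In particular, $\dim\mathcal S/\mathcal T\le D(N,L)$.*

*Proof.* Put $M=\max(l,N)$ and $\varepsilon=1/(M+2)$. Define the *energy* of a row to be the real number
$$E(r)=\sum_{0\le i<k\le L+1}\varepsilon^{k-i}\,r_ir_k .$$
The energy of a marked word is the sum of the energies of its rows.

Suppose that the array of a marked word $V$ is not thin. Then for some $j$ it contains a $\prec_j$-chain of $n+1$ rows. For this $j$, put
$$\xi(r)=\sum_{i=0}^{j}\varepsilon^{j-i}r_i,\qquad \eta(r)=\sum_{k=j+1}^{L+1}\varepsilon^{k-j}r_k .$$
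Since $\varepsilon^{k-i}=\varepsilon^{j-i}\varepsilon^{k-j}$, we have

$$E(r)=E'(\lambda_j(r))+E''(\rho_j(r))+\xi(r)\eta(r), \tag{4}$$

where $E'$ and $E''$ collect the terms lying entirely on one side of the cut. All entries of a row lie in $[0,M]$, and $M\varepsilon/(1-\varepsilon)<1$. Hence $\xi$ is a strictly increasing function of $\lambda_j$, and $\eta$ is a strictly increasing function of $\rho_j$.

List the rows of the chain as $r^{(0)},\dots,r^{(n)}$ in their order of occurrence in $V$. Put $\xi_k=\xi(r^{(k)})$ and $\eta_k=\eta(r^{(k)})$. The $\xi_k$ are distinct, the $\eta_k$ are distinct, and the chain condition gives
$$\xi_k<\xi_{k'}\iff\eta_k<\eta_{k'} .$$

Cut $V$ between entries $j$ and $j+1$ of each of these rows. This gives a factorization $V=V_0V_1\cdots V_{n+1}$ of the kind used to define $\mathcal T$. The left half of $r^{(k)}$ is a suffix of $V_k$, and its right half is a prefix of $V_{k+1}$. Every other row lies inside a single piece.

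Now permute $V_1,\dots,V_n$ by some $\sigma\ne\mathrm{id}$. In the new word, $V_k$ is followed by $V_{\pi(k)+1}$ for $0\le k\le n$, where $\pi$ is a nonidentity permutation of $\{0,\dots,n\}$. The uncut rows are unchanged, and the left half of $r^{(k)}$ is joined to the right half of $r^{(\pi(k))}$. By (4), the energy changes by
$$\sum_{k=0}^n\xi_k\eta_{\pi(k)}-\sum_{k=0}^n\xi_k\eta_k .$$
This is negative by the strict rearrangement inequality.

Thus $V$ is congruent modulo $\mathcal T$ to a linear combination of marked words of smaller energy. There are finitely many marked words, so the reduction terminates. The dimension bound follows from Proposition 5. ∎

Reducing the energy need not make a word lexicographically smaller. The next step avoids this difficulty by using only the dimension of $\mathcal S/\mathcal T$.

**Proposition 7.** *Let $\mathcal U$ be the set of tuples $u=(u_1,\dots,u_N)\in(X^L)^N$ such that*
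$$G_0u_1G_1u_2\cdots u_NG_N$$
*is normal for some, possibly empty, words $G_0,\dots,G_N$ over $X$. Then $|\mathcal U|\le D(N,L)$.*

*Proof.* Put $[u]=y_0u_1y_1u_2\cdots u_Ny_N$. It suffices to show that the words $[u]$, for $u\in\mathcal U$, are linearly independent modulo $\mathcal T$.

Suppose that $\sum_{u\in\mathcal U}\gamma_u[u]\in\mathcal T$, with the $\gamma_u$ not all zero. Let $u^*$ be the lexicographically largest tuple with $\gamma_{u^*}\ne0$. Choose words $G_i$ such that $W^*=G_0u_1^*G_1\cdots u_N^*G_N$ is normal, and substitute $y_i\mapsto G_i$.

This substitution maps $\mathcal T$ into $T$. Indeed, in a spanning element of $\mathcal T$, each of $V_1,\dots,V_n$ contains a letter of $X$, and so remains nonempty. We obtain
$$\sum_u\gamma_u\,G_0u_1G_1\cdots u_NG_N\in T .$$
All the blocks $u_k$ have length $L$. So every word in this sum other than $W^*$ that has a nonzero coefficient is smaller than $W^*$ and has the same length. This contradicts the normality of $W^*$. ∎

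**Proof of Theorem B.** Put $k=\lceil\log_2L\rceil\ge2$, $q=ln^2$ and $N=kLq$. With $e$ denoting Euler's number, we have $e(k2^k+1)\le5^k$. This holds for $k=2$, and the left side grows by a factor of at most $3$ when $k$ increases by one. Therefore
$$\binom{N+q}{q}\le\big(e(kL+1)\big)^q\le5^{kq},\qquad\text{so}\qquad D(N,L)\le(5n^2)^N .$$

Let $p=p_W(L)$. We may assume that $p>NL$, since otherwise the claimed bound holds. Choose one occurrence of each factor of length $L$, and number these occurrences $1,\dots,p$ by their starting positions.

Any indices $i_1<\dots<i_N$ with consecutive differences at least $L$ select pairwise disjoint occurrences, and hence a tuple in $\mathcal U$. Different index sets give different tuples, because the $p$ factors are distinct. The number of such index sets is $\binom{p'}{N}$, where $p'=p-(N-1)(L-1)\ge N$. By Proposition 7,
$$\Big(\frac{p'}{N}\Big)^N\le\binom{p'}{N}\le(5n^2)^N .$$
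Hence $p\le NL+p'\le N(L+5n^2)$, which is the claimed bound. ∎

## 5. Proof of Theorem A

The first part of the next proof is the standard argument that many copies of an aperiodic word force reducibility; compare [BK, §2].

**Lemma 8.** *Every normal word $W$ satisfies $s(W)\le4\,p_W(4n)+4$.*

*Proof.* Call a word $v$ of length $4n$ *special* if its suffix of length $3n$ is aperiodic. We count occurrences of special words in $W$ in two ways.

*Upper bound.* Let $v$ be special. Consider the $n$ suffixes obtained by deleting the first $0,1,\dots,n-1$ letters of $v$. All of them are aperiodic. None is a prefix of another, since the longer one would then have a period less than $n$. Sort them as $w_1>\dots>w_n$.

Suppose that $v$ has $n$ disjoint occurrences in $W$. Selecting $w_k$ in the $k$-th occurrence gives a factorization $W=V_0V_1\cdots V_{n+1}$ in which $V_k$ begins with $w_k$ for $1\le k\le n$. If $\sigma\ne\mathrm{id}$, the least $k$ moved by $\sigma$ satisfies $\sigma(k)>k$, so the permuted word is smaller than $W$. By (N), this is impossible.

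Distinct occurrences of $v$ start at least $n$ letters apart, because $v$ is aperiodic. So the first, fifth, ninth, … occurrences are pairwise disjoint, and $v$ occurs at most $4(n-1)$ times. In total, $W$ contains at most $4(n-1)\,p_W(4n)$ occurrences of special words.

*Lower bound.* Put $s=s(W)$. Take $s$ disjoint occurrences of aperiodic words of length at most $2n$, listed from left to right. Let $b_i$ be the number of letters preceding the $i$-th occurrence. Each occurrence has length at least $n$, so $b_{i+1}-b_i\ge n$. For $3\le i\le s-2$, it follows that
$$b_i\ge2n,\qquad b_i+3n\le|W| .$$

For such $i$ and for $n\le d<2n$, the window of length $4n$ preceded by exactly $b_i-d$ letters lies in $W$. Its last $3n$ letters contain the $i$-th occurrence, so it is special. The numbers $b_i-d$ are all distinct. Thus $W$ contains at least $n(s-4)$ occurrences of special words.

Comparing the two bounds gives $n(s-4)\le4(n-1)\,p_W(4n)$. ∎

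Now let $W$ be normal. For $n\ge2$ we have $\lceil\log_24n\rceil\le3\log_2n$ and $4n+5n^2\le7n^2$. Theorem B with $L=4n$ therefore gives
$$p_W(4n)\le84\,l\,n^5\log_2n .$$
By Lemma 8,
$$s(W)+1\le336\,l\,n^5\log_2n+5\le B .$$
By Proposition 3, $W$ has properties 1 and 2. Every word is congruent modulo $T$ to a linear combination of normal words of the same length, so Theorem A holds over fields.

Finally, let $R$ be any commutative ring. Let $\mathcal W_m$ be the set of words of length $m$ with properties 1 and 2. This set depends only on $m$, $l$ and $n$. Let $Q_m$ be the quotient of the free $R$-module on $X^m$ by the span of $\mathcal W_m$ and of the elements (2) of degree $m$. For every maximal ideal $\mathfrak m$ of $R$, the field case, applied to the reduction of (1) modulo $\mathfrak m$, gives $Q_m/\mathfrak mQ_m=0$. Since $Q_m$ is finitely generated, Nakayama's lemma shows that its localization at every maximal ideal is zero. Hence $Q_m=0$, and Theorem A follows. ∎

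## References

[BK] A. Ya. Belov and M. I. Kharitonov, *Subexponential estimates in Shirshov's theorem on height*, Sb. Math. **203** (2012), 534–553; arXiv:1207.2987.

[DKK] V. I. Danilov, A. V. Karzanov and G. A. Koshevoy, *Coherent fans in the space of flows in framed graphs*, Proceedings of FPSAC 2012, DMTCS Proc., 481–490.

[Do] M. Domokos, *Polynomial bound for the nilpotency index of finitely generated nil algebras*, Algebra Number Theory **12** (2018), 1233–1242.

[GF] T. Gateva-Ivanova and G. Fløystad, *Monomial algebras defined by Lyndon words*, J. Algebra **403** (2014), 470–496. Numbering follows the arXiv version.

[Kh] M. I. Kharitonov, *Estimates in Shirshov height theorem*, arXiv:1411.7435.

[Lo] M. Lothaire, *Combinatorics on Words*, Addison-Wesley, 1983.

[Ra] Yu. P. Razmyslov, *Trace identities of full matrix algebras over a field of characteristic zero*, Izv. Akad. Nauk SSSR Ser. Mat. **38** (1974), 723–756.

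[Sh] A. I. Shirshov, *On rings with identity relations*, Mat. Sb. **43** (1957), 277–283.
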